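\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title[Arithmetic Means of Subsequences of Fourier Partial Sums]{On Zalcwasser's problem for arithmetic means of subsequences of Fourier partial sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{42A20, 42A24, 42C10}

\keywords{Zalcwasser's problem, convex sequences, Ces\`aro means, Calder\'on-Zygmund decomposition, weak type $(1,1)$, Walsh series}

\begin{abstract}
We prove that the arithmetic means of the Fourier partial sums $S_{a_n}f$ converge to $f$ almost everywhere for every $f\in L^1(\T)$ and every convex increasing sequence $(a_n)$. This settles the convex case of a problem raised by Zalcwasser in 1936. The weaker hypothesis $a_{n+1}\ge(1+c/n)a_n$ suffices, and we show that it is the optimal condition of its kind. These results also hold for Ces\`aro means of fractional order and for Walsh series.
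\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\mathbb{R}/\mathbb{Z}$ and $e_m(x):=e^{2\pi imx}$. For $f\in L^1(\T)$ and an integer $a\ge0$ we write
\[
S_af=\sum_{|m|\le a}\widehat f(m)\,e_m,\qquad \mathcal{C}f=\sup_{a\ge0}|S_af|.
\]
By the theorem of Carleson \cite{carl66} and Hunt \cite{hunt}, $\mathcal{C}$ is bounded on $L^p(\T)$ for $1<p<\infty$. When $f$ is merely integrable, $\mathcal{C}f$ can be infinite almost everywhere, as Kolmogoroff \cite{kolm} showed. No fixed subsequence of the partial sums restores convergence on $L^1$ \cite{goss}, but averaging does, by the Fej\'er-Lebesgue theorem.

In 1936 Zalcwasser \cite{zal} combined these two operations. Throughout the paper, $(a_n)_{n\ge1}$ denotes a strictly increasing sequence of positive integers, and
\[
\sigma_Nf:=\frac1N\sum_{n=1}^NS_{a_n}f .
\]
He proved that $\sigma_Nf\to f$ almost everywhere for all $f\in L^1(\T)$ when $a_n=n^2$. He then asked about other sequences, and about the Ces\`aro means of fractional order
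\[
\sigma^\alpha_Nf:=\frac1{A^\alpha_{N-1}}\sum_{n=1}^NA^{\alpha-1}_{N-n}\,S_{a_n}f,\qquad A^\alpha_m=\binom{m+\alpha}{m},\qquad 0<\alpha\le1 .
\]
Note that $\sigma_N^1=\sigma_N$. Much of the later work concerns \emph{convex} sequences, those for which $a_{n+1}-a_n$ is nondecreasing. For such a sequence there are three natural questions:
\begin{itemize}
\item Does $\sigma_Nf\to f$ uniformly for every continuous $f$?
\item Does $\sigma_Nf\to f$ at all Lebesgue points, for every $f\in L^1(\T)$?
\item Does $\sigma_Nf\to f$ almost everywhere, for every $f\in L^1(\T)$?
\end{itemize}

\noindent The first question was answered by Zagorodni\u{\i} and Trigub \cite{zt} and by Carleson \cite{carl83}: the necessary and sufficient condition is $\log a_n=O(\sqrt n)$. For the second, Belinsky \cite{bel} found an admissible sequence of size $\exp(n^{1/3})$ and conjectured that the criterion is the same. Goginava has recently disproved this conjecture with a convex sequence satisfying $a_n\le7n^8$ \cite{gogbel}. He has also shown that polynomial sequences are admissible, for every $0<\alpha\le1$ \cite{gogpol}.

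The main results on the third question are due to G\'at. He showed in \cite{gat24} that some hypothesis on $(a_n)$ is needed, and he proved the following in \cite{gat19} and \cite{gat26}.

\begin{theorem}[G\'at]\label{gat}
Let $f\in L^1(\T)$.
\begin{enumerate}
\item[(i)] If $a_{n+1}\ge(1+n^{-\eta})a_n$ for some $0<\eta<\frac12$, then $\sigma_Nf\to f$ almost everywhere.
\item[(ii)] If $(a_n)$ is convex, then the logarithmic means $\frac1{\log N}\sum_{n\le N}\frac1nS_{a_n}f$ converge to $f$ almost everywhere.
\end{enumerate}
\end{theorem}

For the Walsh system, lacunary sequences and logarithmic means are treated in \cite{gat10}, and divergence in \cite{bg}. Goginava \cite{gogwalsh} proved the Walsh analogue of (i) for all $\eta<1$, and pointed out that his method does not reach $\eta=1$.

\bigskip
In this paper we answer the third question. In contrast with the first two, the answer is positive for every convex sequence.

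\begin{theorem}\label{convex}
Let $(a_n)$ be convex and $0<\alpha\le1$. Then $\sigma_N^\alpha f\to f$ almost everywhere for every $f\in L^1(\T)$.
\end{theorem}

This contains Theorem \ref{gat}(ii), since convergence of arithmetic means implies convergence of logarithmic means. We also obtain the sharp form of Theorem \ref{gat}(i).

\begin{theorem}\label{gaps}
Let $(\omega_n)$ be a nonincreasing sequence of positive numbers, and consider the condition
\begin{equation}\label{gap}
a_{n+1}\ge(1+\omega_n)a_n\qquad\text{for all }n\ge1 .
\end{equation}
\begin{enumerate}
\item[(i)] If $\inf_nn\omega_n>0$, then \eqref{gap} implies that $\sigma^\alpha_Nf\to f$ almost everywhere for all $f\in L^1(\T)$ and $0<\alpha\le1$.
\item[(ii)] If $\inf_nn\omega_n=0$, then there are a sequence satisfying \eqref{gap} and an $f\in L^1(\T)$ such that $\limsup_N|\sigma_Nf|=\infty$ almost everywhere.
\end{enumerate}
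\end{theorem}

Both convergence statements come from a theorem that places no condition on the individual gaps. It only limits the proportion of terms that can cluster together. For $0<\delta\le1$ let
\[
\rho(\delta):=\sup_{n\ge1/\delta}\ \frac1n\,\#\{m:\ a_n\le a_m\le(1+\delta)a_n\},
\]
and consider the condition
\begin{equation}\label{modulus}
\rho(\delta)\le C_0\Big(\log\frac2\delta\Big)^{-\gamma}\qquad\text{for all }0<\delta\le1 .
\end{equation}

\begin{theorem}\label{main}
\begin{enumerate}
\item[(i)] Suppose that \eqref{modulus} holds with some $\gamma>1$, and let $0<\alpha\le1$. Then for all $f\in L^1(\T)$ and $\lambda>0$,
\begin{equation}\label{weak}
\Big|\Big\{\sup_{N\ge1}|\sigma^\alpha_Nf|>\lambda\Big\}\Big|\le\frac{C(C_0,\gamma,\alpha)}{\lambda}\|f\|_1,
\end{equation}
and $\sigma^\alpha_Nf\to f$ almost everywhere.
\item[(ii)] There are a sequence satisfying \eqref{modulus} with $\gamma=1$ and an $f\in L^1(\T)$ such that $\limsup_N|\sigma_Nf|=\infty$ almost everywhere.
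\end{enumerate}
\end{theorem}

Condition \eqref{modulus} is easy to check for irregular sequences as well.

\begin{corollary}\label{primes}
Let $(a_n)$ be a convex sequence, or the sequence of $d$-th powers of the primes for some integer $d\ge1$. Then the conclusions of Theorem \ref{main}(i) hold for $(a_n)$ and for every subsequence $(a_{n_k})$ with $n_k=O(k)$.
\end{corollary}

Theorems \ref{convex}, \ref{gaps} and \ref{main}(i) and Corollary \ref{primes} hold for the Walsh-Paley system too.

\medskip
Our starting point is Wilson's real-variable approach to strong summability \cite{wilson}. He showed that for $f\in L^1(\T)$ and $\lambda>0$ there is a set $E$ with $|E|\le1/\lambda$ such that
\begin{equation}\label{wilsonineq}
\sup_{N\ge1}\frac1N\sum_{n=1}^N\int_{\T\setminus E}|S_nf|^2\le C\lambda\|f\|_1^2 .
\end{equation}
His idea is to use one Calder\'on-Zygmund decomposition for all frequencies, and to sort the bad intervals into those shorter and those longer than the wavelength. The short ones give a bounded function after de la Vall\'ee Poussin smoothing. The long ones are estimated in $L^2$ away from $E$.

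We follow this scheme, but two things have to change. The supremum must be brought inside the integral. We must also keep the cancellation between different values of $n$, because strong summability fails along convex sequences (Proposition \ref{strong}). Both are achieved through the following observation. Up to a harmless error, bad intervals of length $2^{-j}$ contribute to $S_af$ only frequencies within $2^j$ of $\pm a$. Contributions of intervals that are long compared with $1/a_n$ are therefore nearly orthogonal as $n$ varies, and the gain can be summed over all $n$ with the weight $1/n$.

Other ingredients also have precedents. Estimating the bad function in $L^2$, with its pieces grouped by relative scale, goes back to Fefferman \cite{fef} and Christ \cite{christ}. G\'at's proof of Theorem \ref{gat}(i) already combines a Calder\'on-Zygmund decomposition with orthogonality between partial sums corrected by de la Vall\'ee Poussin means. Here the width of the correction is matched to the length of each bad interval.

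Section 2 contains the estimates for short and long intervals, which do not involve the sequence $(a_n)$. In Section 3 we prove the main maximal inequality, carry it over to Walsh series, and prepare the counterexamples. Section 4 deduces the results stated above. We do not characterize all individual sequences with the almost everywhere convergence property. That more general question, recorded in \cite{gogbel,gogtrans}, remains open.

\section{Calder\'on-Zygmund decompositions and narrow Fourier support}

We write $X\lesssim Y$ if $X\le CY$, where $C$ depends at most on fixed parameters such as $p,\varepsilon,\alpha,\gamma$ and $C_0$. The \emph{spectrum} of a function is the support of its Fourier transform. In this section $|x|$ denotes the distance from $x\in\T$ to $0$.

For $j\ge0$ let $K_j$ be the Fej\'er kernel with $\widehat{K_j}(m)=(1-2^{-j}|m|)_+$. Then $\|K_j\|_1=1$ and
\begin{equation}\label{fejer}
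0\le K_j(x)\lesssim2^j(1+2^j|x|)^{-2}.
\end{equation}
For an integer $a\ge1$ let $V_{a,j}$ be the de la Vall\'ee Poussin kernel whose Fourier coefficients are $1$ for $|m|\le a$ and $(1-2^{-j}(|m|-a))_+$ for $|m|>a$. Explicitly,
\begin{equation}\label{vp}
V_{a,j}(x)=\frac{\sin^2\pi(a+2^j)x-\sin^2\pi ax}{2^j\sin^2\pi x},\qquad\text{so that}\qquad|V_{a,j}(x)|\le\frac{2^{-j}}{4|x|^2}
\end{equation}
uniformly in $a$. We abbreviate $U_j:=V_{2^j,j}=2K_{j+1}-K_j$. Thus $\|U_j\|_1\le3$ and $0\le\widehat{U_j}\le1$, with $\widehat{U_j}(m)=1$ for $|m|\le2^j$ and $\widehat{U_j}(m)=0$ for $|m|\ge2^{j+1}$.

Let $P_+$ be the projection onto the strictly positive frequencies, and put
\begin{equation}\label{R}
R_{a,j}u:=\sum_{m>a}\big(1-2^{-j}(m-a)\big)_+\widehat u(m)e_m=e_aP_+\big(K_j*(e_{-a}u)\big).
\end{equation}
Comparing Fourier coefficients, we have for real-valued $u\in L^1(\T)$
\begin{equation}\label{split}
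S_au=V_{a,j}*u-2\operatorname{Re}R_{a,j}u .
\end{equation}

Now fix a real-valued $f$ with $\|f\|_1<1$, and perform a Calder\'on-Zygmund decomposition at height $1$. Let $\mathcal{B}$ be the collection of maximal dyadic intervals $I$ with $\int_I|f|>|I|$. For $I\in\mathcal{B}$ and $j\ge1$ set
\[
b_I:=\Big(f-\frac1{|I|}\int_If\Big)\chi_I,\qquad B_j:=\sum_{I\in\mathcal{B},\ |I|=2^{-j}}b_I,\qquad\beta_j:=\sum_{I\in\mathcal{B},\ |I|=2^{-j}}|I| .
\]
For $j\le0$ we put $B_j=0$ and $\beta_j=0$. Let $g:=f-\sum_jB_j$ and $E:=\bigcup_{I\in\mathcal{B}}3\cdot I$, where $3\cdot I$ is the concentric arc of triple length. The intervals in $\mathcal{B}$ are disjoint, and
\begin{equation}\label{cz}
\int b_I=0,\quad\|b_I\|_1\le4|I|,\quad\sum_j\beta_j\le\|f\|_1,\quad|E|\le3\|f\|_1,\quad\|g\|_2^2\le2\|f\|_1 .
\end{equation}

For $a\ge1$ let $k(a):=\lfloor\log_2a\rfloor$. We regard an interval of length $2^{-j}$ as short for $S_a$ if $j>k(a)-4$, and as long otherwise. The short intervals can be controlled without any averaging.

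\begin{proposition}\label{short}
The function $G_1:=\sup_{a\ge1}\big|S_a\big(\sum_{j>k(a)-4}B_j\big)\big|$ satisfies $\|G_1\|_2^2\lesssim\|f\|_1$.
\end{proposition}

\begin{proof}
For $k\ge0$ let $b^{(k)}:=\sum_{j>k-4}B_j$ and $u_k:=U_{k+1}*b^{(k)}$. If $k(a)=k$, then $S_ab^{(k)}=S_au_k$. Hence $G_1^2\le\sum_k(\mathcal{C}u_k)^2$, and the Carleson-Hunt theorem gives
\[
\|G_1\|_2^2\lesssim\sum_{k\ge0}\|u_k\|_2^2\le\sum_{k\ge0}\|u_k\|_\infty\|u_k\|_1 .
\]
Let $J$ be an arc of length $2^{-k}$. The intervals $I\in\mathcal{B}$ with $|I|\le2^{3-k}$ that meet $J$ have total length at most $17\cdot2^{-k}$, so $\int_J|b^{(k)}|\lesssim2^{-k}$. Cutting $\T$ into such arcs and using \eqref{fejer}, we find
\[
\|u_k\|_\infty\lesssim\sum_{m\ge0}(1+m)^{-2}\lesssim1 .
\]
On the other hand, $b_I$ has mean zero, so by Bernstein's inequality
\[
\|U_{k+1}*b_I\|_1\le|I|\,\|U_{k+1}'\|_1\|b_I\|_1\lesssim2^k|I|^2 .
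\]
Therefore $\sum_k\|u_k\|_1\lesssim\sum_j\beta_j\sum_{k<j+4}2^{k-j}\lesssim\|f\|_1$.
\end{proof}

For the long intervals we apply \eqref{split} to $B_j$ with the same value of $j$. The next proposition estimates the two resulting terms. Its second part rests on a classical bound for Marcinkiewicz integrals (see \cite{fs}), whose short proof we include.

\begin{proposition}\label{long}
\begin{enumerate}
\item[(i)] The function $G_2:=\sum_{j\ge1}\sup_{a\ge1}|V_{a,j}*B_j|$ satisfies $\int_{\T\setminus E}G_2\lesssim\|f\|_1$.
\item[(ii)] Let $1<p<\infty$. For every $a\ge1$ and every finite set $\Gamma$ of positive integers,
\[
\Big\|\sum_{j\in\Gamma}R_{a,j}B_j\Big\|_p^p\lesssim\sum_{j\in\Gamma}\beta_j .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
If $x\notin E$ and $y\in I\in\mathcal{B}$, then $|x-y|\ge|I|$. By \eqref{vp} and \eqref{cz},
\[
\int_{\T\setminus E}G_2\le\sum_{I\in\mathcal{B}}\|b_I\|_1\int_{|t|\ge|I|}\frac{|I|}{4|t|^2}\,dt\le2\|f\|_1 ,
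\]
which is (i).

By \eqref{R} and M.~Riesz's theorem that $P_+$ is bounded on $L^p$,
\[
\Big\|\sum_{j\in\Gamma}R_{a,j}B_j\Big\|_p\lesssim\Big\|\sum_{j\in\Gamma}K_j*|B_j|\Big\|_p .
\]
Let $\psi\ge0$ with $\|\psi\|_{p'}=1$, and let $\psi^*$ be its Hardy-Littlewood maximal function. If $|I|=2^{-j}$ and $y,z\in I$, then $K_j*\psi(y)\lesssim\psi^*(z)$ by \eqref{fejer}. Consequently,
\[
\int(K_j*|b_I|)\,\psi=\int|b_I|\,(K_j*\psi)\lesssim\int_I\psi^* .
\]
Sum this over all $I\in\mathcal{B}$ with $|I|=2^{-j}$, $j\in\Gamma$. These intervals are disjoint, so H\"older's inequality and the maximal theorem bound the sum by a constant times $(\sum_{j\in\Gamma}\beta_j)^{1/p}$. Part (ii) follows by duality.
\end{proof}

The spectrum of $R_{a,j}B_j$ lies in $[a,a+2^j]$. We exploit this through a standard $L^p$ form of orthogonality; compare \cite{tvv}.

\begin{lemma}\label{orth}
Let $F_1,\dots,F_L$ be trigonometric polynomials such that the spectrum of $F_n$ lies in $\{m:|m-c_n|\le2^{s_n}\}$, where $c_n$ and $s_n\ge0$ are integers. Suppose that each integer belongs to at most $\Lambda$ of the sets $\{m:|m-c_n|<2^{s_n+1}\}$. Then for $2\le p<\infty$,
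\[
\Big\|\sum_{n=1}^LF_n\Big\|_p^p\le3^p\Lambda L^{p-2}\sum_{n=1}^L\|F_n\|_p^p .
\]
\end{lemma}

\begin{proof}
Consider the linear map $(u_1,\dots,u_L)\mapsto\sum_n(e_{c_n}U_{s_n})*u_n$, acting on functions on $\T\times\{1,\dots,L\}$. By Plancherel and Cauchy-Schwarz, its norm from $L^2$ to $L^2$ is at most $\Lambda^{1/2}$. Its norm from $L^\infty$ to $L^\infty$ is at most $3L$. By the Riesz-Thorin theorem, its norm from $L^p$ to $L^p$ is at most $\Lambda^{1/p}(3L)^{1-2/p}$. It sends $(F_1,\dots,F_L)$ to $\sum_nF_n$.
\end{proof}

\section{Fourier Series}

We now bring in the sequence $(a_n)$. To treat all orders $\alpha$ at once, we average over the dyadic intervals of indices
\[
W_{h,l}:=\{n:\ l2^h\le n<(l+1)2^h\},\qquad h\ge0,\quad l\ge1 .
\]
For $\varepsilon>0$ define
\[
\mathcal{M}_\varepsilon f:=\sup_{h\ge0,\ l\ge1}\ l^{-\varepsilon}\Big|2^{-h}\sum_{n\in W_{h,l}}S_{a_n}f\Big| .
\]

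\begin{theorem}\label{maximal}
Suppose that \eqref{modulus} holds with some $\gamma>1$, and let $\varepsilon>0$. Then
\[
|\{\mathcal{M}_\varepsilon f>\lambda\}|\lesssim\lambda^{-1}\|f\|_1
\]
for all $f\in L^1(\T)$ and $\lambda>0$.
\end{theorem}

\begin{proof}
We may assume that $f$ is real-valued, that $\lambda=1$, and that $\|f\|_1<1$. With the notation of Section 2, put
\[
k_n:=k(a_n),\qquad F_n:=\sum_{1\le j\le k_n-4}R_{a_n,j}B_j .
\]
By \eqref{split},
\[
S_{a_n}f=S_{a_n}g+S_{a_n}\Big(\sum_{j>k_n-4}B_j\Big)+\sum_{1\le j\le k_n-4}V_{a_n,j}*B_j-2\operatorname{Re}F_n .
\]
Hence $\mathcal{M}_\varepsilon f\le\mathcal{C}g+G_1+G_2+2G_3$, where
\[
G_3:=\sup_{h,l}\ l^{-\varepsilon}\Big|2^{-h}\sum_{n\in W_{h,l}}F_n\Big| .
\]
The set where $\mathcal{C}g+G_1+G_2>\frac12$ has measure $\lesssim\|f\|_1$. This follows from Chebyshev's inequality together with \eqref{cz}, the Carleson-Hunt theorem, and Propositions \ref{short} and \ref{long}(i).

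Fix $p\ge2$ with $\varepsilon p>3$. It remains to prove that for every $l\ge1$,
\begin{equation}\label{goal}
\sum_{h\ge0}\Big\|2^{-h}\sum_{n\in W_{h,l}}F_n\Big\|_p^p\lesssim l^2\|f\|_1 .
\end{equation}
Indeed, \eqref{goal} gives $\|G_3\|_p^p\lesssim\sum_ll^{2-\varepsilon p}\|f\|_1\lesssim\|f\|_1$, and so $|\{G_3>\frac14\}|\lesssim\|f\|_1$.

We group the terms of $F_n$ according to the size of $k_n-j$. For $\nu\ge2$ let
\[
\delta_\nu:=2^{4-2^\nu},
\]
and let $\nu_n$ be the largest $\nu$ with $n\ge1/\delta_\nu$. Since $\delta_2=1$, we have $\nu_n\ge2$. Set
\[
\Gamma_{n,\nu}:=
\begin{cases}
\{j\ge1:\ 2^\nu\le k_n-j<2^{\nu+1}\}&\text{if }2\le\nu<\nu_n,\\
\{j\ge1:\ 2^\nu\le k_n-j\}&\text{if }\nu=\nu_n,\\
\emptyset&\text{if }\nu>\nu_n,
\end{cases}
\]
and $F_{n,\nu}:=\sum_{j\in\Gamma_{n,\nu}}R_{a_n,j}B_j$. Then $F_n=\sum_{\nu\ge2}F_{n,\nu}$. We need two counting facts. The first limits how often a given scale is used, and the second limits the overlap of the spectra.

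\medskip
{\bf Claim 1:} For all $j\ge1$ and $\nu\ge2$ we have $\displaystyle\sum_{n:\ j\in\Gamma_{n,\nu}}\frac1n\lesssim2^\nu$.
\medskip

\noindent Fix $k$, and let $n_0$ be the least index with $k_{n_0}=k$, if there is one. Every $n$ with $k_n=k$ satisfies $a_{n_0}\le a_n\le2a_{n_0}$, so there are at most $\rho(1)n_0$ such indices. Thus $\sum_{n:\,k_n=k}1/n\le\rho(1)$. If $j\in\Gamma_{n,\nu}$ and $\nu<\nu_n$, then $k_n$ is confined to $2^\nu$ values, so these $n$ contribute at most $\rho(1)2^\nu$. If $\nu=\nu_n$, then $n<2^{2^{\nu+1}}$, so these $n$ contribute at most $2^{\nu+1}$. This proves the claim.

\medskip
When $\Gamma_{n,\nu}\ne\emptyset$, the integer $s_n:=k_n-2^\nu$ is positive, and the spectrum of $F_{n,\nu}$ lies within $2^{s_n}$ of $a_n$.

\medskip
{\bf Claim 2:} Fix $\nu,h,l$ and an integer $m$. At most $2l2^h\rho(\delta_\nu)$ indices $n\in W_{h,l}$ satisfy both $\Gamma_{n,\nu}\ne\emptyset$ and $|m-a_n|<2^{s_n+1}$.
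\medskip

\noindent Let $n$ be the least such index, and let $n'$ be any such index. We have $2^{s_n+1}\le\delta_\nu a_n/8$, and likewise for $n'$. Therefore
\[
(1-\delta_\nu/8)\,a_{n'}\le m\le(1+\delta_\nu/8)\,a_n ,
\]
which implies $a_n\le a_{n'}\le(1+\delta_\nu)a_n$. Moreover $n\ge1/\delta_\nu$, because $\Gamma_{n,\nu}\neq\emptyset$ forces $\nu\le\nu_n$. By the definition of $\rho$, there are at most $n\rho(\delta_\nu)$ choices of $n'$. Since $n<2l2^h$, the claim follows.

\medskip
Apply Lemma \ref{orth} to those $F_{n,\nu}$ with $n\in W_{h,l}$ and $\Gamma_{n,\nu}\ne\emptyset$. There are at most $2^h$ of them. By Claim 2 and Proposition \ref{long}(ii),
\begin{align*}
\Big\|2^{-h}\sum_{n\in W_{h,l}}F_{n,\nu}\Big\|_p^p
&\lesssim l\,2^{-h}\rho(\delta_\nu)\sum_{n\in W_{h,l}}\|F_{n,\nu}\|_p^p\\
&\lesssim l^2\rho(\delta_\nu)\sum_{n\in W_{h,l}}\frac1n\sum_{j\in\Gamma_{n,\nu}}\beta_j ,
\end{align*}
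where we used $2^{-h}\le2l/n$ on $W_{h,l}$. For fixed $l$ the sets $W_{h,l}$, $h\ge0$, are disjoint. Summing in $h$ and using Claim 1, we obtain
\[
\sum_{h\ge0}\Big\|2^{-h}\sum_{n\in W_{h,l}}F_{n,\nu}\Big\|_p^p\lesssim l^2\,2^\nu\rho(\delta_\nu)\sum_j\beta_j\lesssim l^2\,2^{-(\gamma-1)\nu}\|f\|_1 .
\]
The last step uses \eqref{modulus} and $\log_2(2/\delta_\nu)=2^\nu-3\ge2^{\nu-2}$. Since $\gamma>1$, the $p$-th roots of these bounds are summable in $\nu$. The triangle inequality in $\ell^p(L^p)$ now gives \eqref{goal}.
\end{proof}

\subsection{Walsh Series}

In this subsection only, $w_m$ denotes the $m$-th Walsh-Paley function on $[0,1)$, and $S_af=\sum_{m<a}\langle f,w_m\rangle w_m$. Let $\E_j$ be the operator of averaging over dyadic intervals of length $2^{-j}$. For $a=\sum_s\epsilon_s2^s$ with $\epsilon_s\in\{0,1\}$, put $\Pi_a:=\sum_s\epsilon_s(\E_{s+1}-\E_s)$. We use three classical facts, all of which can be found in \cite{sws}:
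\begin{itemize}
\item the identity $S_af=w_a\Pi_a(w_af)$;
\item Paley's theorem that the $\Pi_a$ are uniformly bounded on $L^p$ for $1<p<\infty$;
\item the Billard-Sj\"olin theorem that $\sup_a|S_af|$ is bounded on $L^2$.
\end{itemize}

\begin{proposition}\label{walsh}
Theorem \ref{maximal} holds for the Walsh-Paley system.
\end{proposition}

\begin{proof}
We use the same Calder\'on-Zygmund decomposition and check the analogues of the three results of Section 2.

If $k(a)=k$, then $S_ab^{(k)}=S_a\E_{k+1}b^{(k)}$. For $j>k$ we have $\E_{k+1}B_j=0$. For $k-3\le j\le k$, the function $\E_{k+1}B_j$ is bounded by $64$ and is supported on a set of measure $\beta_j$. Thus $\sum_k\|\E_{k+1}b^{(k)}\|_2^2\lesssim\|f\|_1$, and Proposition \ref{short} follows from the Billard-Sj\"olin theorem.

For the long intervals, replace \eqref{R} by $R_{a,j}u:=w_a\Pi_a\E_j(w_au)$. If $s\ge j$, then $(\E_{s+1}-\E_s)(w_aB_j)$ vanishes outside $E$. Hence $S_aB_j=R_{a,j}B_j$ outside $E$, and there is no term $G_2$. The function $\sum_{j\in\Gamma}\E_j(w_aB_j)$ is bounded by $4$ and is supported on a set of measure $\sum_{j\in\Gamma}\beta_j$. So Paley's theorem gives Proposition \ref{long}(ii).

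Finally, for $j\le s$ the Walsh spectrum of $R_{a,j}B_j$ lies in the dyadic interval of integers of length $2^s$ that contains $a$. The orthogonal projection onto this interval is $u\mapsto w_a\E_s(w_au)$, which is a contraction on $L^\infty$. The proof of Lemma \ref{orth} therefore applies to the functions $F_{n,\nu}$, with these projections in place of the convolutions.

Outside $E$ we have $\mathcal{M}_\varepsilon f\le\sup_a|S_ag|+G_1+G_3$, and the proof of \eqref{goal} is unchanged.
\end{proof}

\subsection{Divergence}

We return to the trigonometric system. The counterexamples rely on Stein's theorem \cite{stein} in the following form. Let $(T_k)$ be a countable family of convolution operators on $\T$, or on the dyadic group, with bounded kernels. If $\sup_k|T_kf|$ is not of weak type $(1,1)$, then $\sup_k|T_kf|=\infty$ almost everywhere for some $f\in L^1$.

A dilation collapses a cluster of indices to a single index. This device is used by Goginava in \cite{gogtrans}, and we need the following version of it.

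\begin{lemma}\label{transfer}
Let $(T_k)_{k\ge1}$ be operators such that $\sup_k|T_kf|$ is not of weak type $(1,1)$. Suppose that for every $L$ there are positive integers $Q,N_1,\dots,N_L$ with
\[
T_k=\frac1{N_k}\sum_{N_k\le n<2N_k}S_{\lfloor a_n/Q\rfloor},\qquad1\le k\le L .
\]
Then $\limsup_N|\sigma_Nf|=\infty$ almost everywhere for some $f\in L^1(\T)$.
\end{lemma}

\begin{proof}
Let $f_Q(x):=f(Qx)$. Then $S_af_Q(x)=(S_{\lfloor a/Q\rfloor}f)(Qx)$, and so
\[
\max_{k\le L}|T_kf(Qx)|\le3\sup_N|\sigma_Nf_Q(x)| .
\]
The map $x\mapsto Qx$ preserves measure, and $L$ is arbitrary. Hence $\sup_N|\sigma_Nf|$ is not of weak type $(1,1)$, and Stein's theorem applies.
\end{proof}

To reach the endpoint $\gamma=1$ we use a sum of point masses in the spirit of Kolmogoroff's example. Let $16\le H\le t_0<t_1<\dots<t_{H/4}$ be powers of $4$. For integers $0\le l,v<H/4$ put
\[
y_l:=\frac1{t_l}\Big\lfloor t_l\,\frac{l+1/3}{H}\Big\rfloor,\qquad J_v:=\Big[\frac{v+1/2}H,\frac{v+3/4}H\Big],
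\]
and let $\mu$ be the measure that has mass $1/H$ at each $y_l$. Its total mass is $\frac14$, and $l\le Hy_l\le l+\frac13$. We write $\{x\}$ for the fractional part of $x$.

\begin{lemma}\label{resonance}
Let $H/8\le v<H/4$, and let $q$ be a power of $4$ with $t_v\le q\le t_{v+1}/100$. Let $M$ be an integer with $M=1$ or $M\ge H$. If $x\in J_v$ and $\frac1{16M}\le\{qx\}<\frac1{8M}$, then
\[
\frac1M\sum_{m=M}^{2M-1}S_{mq}\mu(x)\ge\frac1{12}\log\frac H8-2 .
\]
\end{lemma}

\begin{proof}
The kernel of $S_a$ is $\sin(2\pi at)\cot(\pi t)+\cos(2\pi at)$. So the left-hand side is at least
\begin{equation}\label{cot}
\frac1H\sum_{0\le l<H/4}\phi\big(q(x-y_l)\big)\cot\pi(x-y_l)-\frac14,\qquad\phi(\theta):=\frac1M\sum_{m=M}^{2M-1}\sin2\pi m\theta .
\end{equation}

Let $l\le v$. Then $qy_l$ is an integer, and $m\{qx\}\in[\frac1{16},\frac14]$ for $M\le m<2M$. Hence $\phi(q(x-y_l))\ge\sin\frac\pi8>\frac13$. Also $0<x-y_l\le(v+1-l)/H\le\frac14$, and $\cot\pi t\ge1/(4t)$ for $0<t\le\frac14$. These $l$ therefore contribute to \eqref{cot} at least
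\[
\frac1{12}\sum_{l=0}^v\frac1{v+1-l}\ge\frac1{12}\log\frac H8 .
\]

Let $l>v$. Then $-\frac14<x-y_l\le-\frac1{4H}$, so $-2H\le\cot\pi(x-y_l)<0$. Since $q/H$ is a power of $4$, we have $q(l+\frac13)/H\equiv\frac13\pmod1$. The number $qy_l$ falls short of $q(l+\frac13)/H$ by at most $q/t_l\le\frac1{100}$. It follows that $q(x-y_l)$ is congruent modulo $1$ to some $\theta\in[-\frac13,-\frac16]$. If $M=1$, then $\phi(\theta)<0$ and the summand is positive. If $M\ge H$, then $|\phi(\theta)|\le(M|\sin\pi\theta|)^{-1}\le2/H$ and the summand is at least $-4$. In both cases these $l$ contribute at least $-1$ to \eqref{cot}.
\end{proof}

For $k\ge1$ let $M_k$ be the least power of $4$ with $M_k\ge k$, and let $q_k:=4^k/M_k$. Since $M_k<4k\le2^{k+1}$, we have $M_k\le2^k$. Thus $q_k$ is a power of $4$ and $q_k\ge2^k$.

\begin{proposition}\label{model}
Let $T_k:=\frac1{M_k}\sum_{m=M_k}^{2M_k-1}S_{mq_k}$. Then $\sup_k|T_kf|$ is not of weak type $(1,1)$.
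\end{proposition}

\begin{proof}
Let $X_k$ be the set of $x\in[0,1)$ with $\frac1{16M_k}\le\{q_kx\}<\frac1{8M_k}$. Then $|X_k|=1/(16M_k)$, so $\sum_k|X_k|=\infty$.

Write $q_k=4^{d_k}$. A point lies in $X_k$ exactly when its base $4$ digits in positions $d_k+1,\dots,k+1$ are $0$ and its digit in position $k+2$ is $1$. Let $k<k'$. If $d_{k'}\le k+1$, then $X_k$ and $X_{k'}$ prescribe different digits in position $k+2$, so they are disjoint. Otherwise they depend on disjoint sets of digits, so they are independent. Hence the variance of any finite sum $Z=\sum_{k\in\mathcal{K}}\chi_{X_k}$ is at most its mean, and Chebyshev's inequality gives
\[
|\{Z=0\}|\le\Big(\sum_{k\in\mathcal{K}}|X_k|\Big)^{-1}.
\]

Fix $H$ and put $t_0=H$. Given $t_v$, we can thus choose a finite set $\mathcal{K}_v$ of indices $k$ with $q_k\ge t_v$ and $M_k\ge H$ such that
\[
\Big|\bigcup_{k\in\mathcal{K}_v}X_k\Big|\ge1-\frac1{8H} .
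\]
We then choose $t_{v+1}\ge100\max_{k\in\mathcal{K}_v}q_k$. Let $\mu$ be the resulting measure. Put $f:=U_s*\mu$, with $s$ so large that $T_kf=T_k\mu$ for all $k\in\bigcup_v\mathcal{K}_v$. Then $\|f\|_1\le1$.

For each of the $H/8$ values of $v$ with $H/8\le v<H/4$, Lemma \ref{resonance} shows that $\sup_k|T_kf|\ge\frac1{12}\log\frac H8-2$ on a subset of $J_v$ of measure at least $\frac1{8H}$. So this inequality holds on a set of measure at least $\frac1{64}$. Since $H$ can be arbitrarily large, the proposition follows.
\end{proof}

The case $M=1$ of Lemma \ref{resonance} shows that Theorem \ref{convex} has no analogue for the strong means studied in \cite{wilson}.

\begin{proposition}\label{strong}
There is an $f\in L^1(\T)$ with $\limsup_N\frac1N\sum_{n=1}^N|S_{4^n}f|=\infty$ almost everywhere.
\end{proposition}

\begin{proof}
By Borel's theorem on normal numbers, for almost every $x$ the set of $n$ with $\frac1{16}\le\{4^nx\}<\frac18$ has density $\frac1{16}$. Fix a large $H$ and put $t_0=H$. Given $t_v$, choose $N_v$ so that, for $x$ outside a set of measure $\frac1{8H}$, at least $N_v/32$ of these $n$ satisfy $t_v\le4^n\le4^{N_v}$. Then choose $t_{v+1}\ge100\cdot4^{N_v}$.

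As in the previous proof, we obtain a real-valued $f$ with $\|f\|_1\le1$ such that
\[
\sup_N\frac1N\sum_{n=1}^N|S_{4^n}f|\gtrsim\log H
\]
on a set of measure at least $\frac1{64}$. Now apply Stein's theorem to the countable family of all operators $\frac1N\sum_{n\le N}\pm S_{4^n}$.
\end{proof}

\section{Conclusion}

We can now prove the results announced in the introduction. In the convergence statements, the Walsh case is obtained by quoting Proposition \ref{walsh} in place of Theorem \ref{maximal}.

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $\varepsilon=\alpha/2$ and $1\le L\le N$. The set $\{N-L+1,\dots,N\}$ is the disjoint union of its maximal dyadic subintervals, and there are at most two of each length. Each is some $W_{h,l}$ with $2^h\le L$ and $1\le l\le N2^{-h}$. Hence
\begin{equation}\label{window}
\Big|\sum_{N-L<n\le N}S_{a_n}f\Big|\le2\sum_{2^h\le L}2^h(N2^{-h})^\varepsilon\mathcal{M}_\varepsilon f\lesssim N^\varepsilon L^{1-\varepsilon}\mathcal{M}_\varepsilon f .
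\end{equation}

Put $c_m:=A_m^{\alpha-1}$ for $0\le m<N$, and $c_N:=0$. This sequence is nonincreasing, $c_m\lesssim(m+1)^{\alpha-1}$, and $A^\alpha_{N-1}\gtrsim N^\alpha$. We sum by parts, apply \eqref{window}, and sum by parts again:
\begin{align*}
A^\alpha_{N-1}|\sigma_N^\alpha f|
&=\Big|\sum_{L=1}^N(c_{L-1}-c_L)\sum_{N-L<n\le N}S_{a_n}f\Big|\\
&\lesssim N^\varepsilon\mathcal{M}_\varepsilon f\sum_{m=0}^{N-1}c_m\big((m+1)^{1-\varepsilon}-m^{1-\varepsilon}\big)\\
&\lesssim N^\varepsilon\mathcal{M}_\varepsilon f\sum_{m=0}^{N-1}(m+1)^{\alpha-1-\varepsilon}\lesssim N^\alpha\mathcal{M}_\varepsilon f .
\end{align*}
So $\sup_N|\sigma_N^\alpha f|\lesssim\mathcal{M}_\varepsilon f$, and \eqref{weak} follows from Theorem \ref{maximal}.

If $u$ is a trigonometric polynomial, then $S_{a_n}u=u$ for all large $n$, so $\sigma_N^\alpha u\to u$ everywhere. Thus
\[
\limsup_{N\to\infty}|\sigma_N^\alpha f-f|\le\sup_N|\sigma_N^\alpha(f-u)|+|f-u| .
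\]
By \eqref{weak}, the left-hand side exceeds $\lambda$ only on a set of measure $\lesssim\lambda^{-1}\|f-u\|_1$. Letting $u\to f$ in $L^1$, we conclude that it vanishes almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $M_k$, $q_k$ and $T_k$ be as in Proposition \ref{model}, and let $Q_L:=4^{L^2}$. Put $a_1=1$. We define the sequence on each block $2^r\le n<2^{r+1}$, $r\ge1$.

There is a unique way to write $r=L(L-1)/2+k$ with $1\le k\le L$. Then $k\le r\le L^2$, so $M_k$ divides $2^r$ and $2^r$ divides $Q_L$. Write each $n$ in the block as $n=m2^r/M_k+t$, with $M_k\le m<2M_k$ and $0\le t<2^r/M_k$, and set
\[
a_n:=Q_L\big(mq_k+tM_k2^{-r}\big).
\]
These integers lie in $[4^kQ_L,2\cdot4^kQ_L)$ and increase by steps of at least $2^{-r}Q_L$. The first term of the next block is at least $4^{k+1}Q_L$, so $(a_n)$ is strictly increasing. Since $\lfloor a_n/Q_L\rfloor=mq_k$, we have
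\[
2^{-r}\sum_{2^r\le n<2^{r+1}}S_{\lfloor a_n/Q_L\rfloor}=T_k .
\]
Proposition \ref{model} and Lemma \ref{transfer} now provide the function $f$.

It remains to verify \eqref{modulus} with $\gamma=1$. Let $n\ge1/\delta$, and let $Y$ be the number of terms of the sequence in $[a_n,(1+\delta)a_n]$. If $n=1$, then $\delta=1$ and $Y=1$. Otherwise, let $n$ lie in the block described above. The interval has length less than $2\delta4^kQ_L$ and contains terms from this block only.

Suppose first that $\delta\ge8^{-k}$. The interval meets at most $2\delta M_k+2$ of the intervals $[mq_kQ_L,(m+1)q_kQ_L)$, and each of these contains at most $2^r/M_k$ terms of the block. Hence
\[
Y\le\Big(2\delta+\frac2k\Big)n\lesssim\frac n{\log(2/\delta)} .
\]
Suppose next that $\delta<8^{-k}$, so that $4^k<\delta^{-2/3}$. The lower bound on the steps gives
\[
Y\le1+2\delta4^k2^r\le3\delta^{1/3}n\lesssim\frac n{\log(2/\delta)} .\qedhere
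\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{gaps}]
(i) Choose $0<c\le1$ with $\omega_n\ge c/n$ for all $n$. Since $1+c/n\ge(1+1/n)^c$, condition \eqref{gap} gives $a_m/a_n\ge(m/n)^c$ for $m\ge n$. Thus $a_n\le a_m\le(1+\delta)a_n$ forces $n\le m\le(1+\delta)^{1/c}n$. It follows that
\begin{equation}\label{lip}
\rho(\delta)\le C(c)\,\delta\qquad\text{for }0<\delta\le1,
\end{equation}
and Theorem \ref{main}(i) applies.

(ii) Since every $\omega_n$ is positive, $\liminf_nn\omega_n=0$. This remains true along the powers of $2$, because $N\omega_N\le2n\omega_n$ whenever $n\le N<2n$.

Start with $a_1=1$ and proceed in stages $L=1,2,\dots$. At stage $L$, choose a power of two $N$ that exceeds all indices used so far and satisfies
\[
N\omega_N\le\frac{2^{-L}}{L+1} .
\]
Extend the sequence up to $a_{N-1}$ in any way consistent with \eqref{gap}. Choose a power of two $d$ so large that $Q:=2^LNd\ge(1+\omega_{N-1})a_{N-1}$, and set
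\[
a_n:=kQ+nd\qquad\text{for }2^{k-1}N\le n<2^kN,\quad1\le k\le L .
\]
Here $0<nd<Q$. For consecutive indices in this range,
\[
a_{n+1}-a_n\ge d\ge(L+1)Q\,\omega_N\ge\omega_na_n ,
\]
so \eqref{gap} holds. Moreover $\lfloor a_n/Q\rfloor=k$ for $2^{k-1}N\le n<2^kN$. By Kolmogoroff's example, $\sup_k|S_kf|$ is not of weak type $(1,1)$. Lemma \ref{transfer} therefore applies with $T_k=S_k$.

The same sequence works for the Walsh system. Since $Q$ is a power of $2$, we have $w_m(\{Qx\})=w_{mQ}(x)$. Hence Lemma \ref{transfer} holds with $\lceil a_n/Q\rceil=k+1$ in place of $\lfloor a_n/Q\rfloor$. Kolmogoroff's example is replaced by Stein's integrable function with almost everywhere divergent Walsh series \cite{stein}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{convex}]
The gaps of a convex sequence are nondecreasing and at least $1$, so
\[
a_n\le a_1+(n-1)(a_{n+1}-a_n)\le a_1n\,(a_{n+1}-a_n).
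\]
This is \eqref{gap} with $\omega_n=1/(a_1n)$, and Theorem \ref{gaps}(i) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{primes}]
If $k\le n_k\le Ck$, then passing to the subsequence $(a_{n_k})$ multiplies $\rho$ by at most $C$. Raising all terms to the power $d$ does not increase $\rho$. Convex sequences satisfy \eqref{lip}, so it only remains to consider the sequence of primes $(p_n)$.

Let $\pi(x)$ count the primes up to $x$. We use Chebyshev's bound $p_n/\log p_n\lesssim n$ and the Brun-Titchmarsh inequality $\pi(x+y)-\pi(x)\le2y/\log y$, valid for $x>0$ and $y>1$ \cite{mv}. Let $n\ge1/\delta$ and $y:=\delta^{1/2}p_n$. Then $y\ge\delta p_n$ and $y\ge p_n^{1/2}$, so
\[
\#\{m:\ p_n\le p_m\le(1+\delta)p_n\}\le1+\frac{4\delta^{1/2}p_n}{\log p_n}\lesssim\delta^{1/2}n .
\]
Thus $\rho(\delta)\lesssim\delta^{1/2}$, and \eqref{modulus} holds for every $\gamma$.
\end{proof}

\bibliographystyle{amsplain}

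\begin{thebibliography}{99}

\bibitem{bel}
E.~S.~Belinsky, {\em Summability of Fourier series with the method of lacunary arithmetical means at the Lebesgue points}, Proc. Amer. Math. Soc. {\bf 125} (1997), 3689--3693.

\bibitem{bg}
I.~Blahota and G.~G\'at, {\em Almost everywhere divergence of Ces\`aro means of subsequences of Walsh-Paley Fourier partial sums}, arXiv:2606.13879 (2026).

\bibitem{carl66}
L.~Carleson, {\em On convergence and growth of partial sums of Fourier series}, Acta Math. {\bf 116} (1966), 135--157.

\bibitem{carl83}
L.~Carleson, {\em Appendix to the paper of J.-P.~Kahane and Y.~Katznelson}, Studies in Pure Mathematics, Birkh\"auser, Basel, 1983, pp.~411--413.

\bibitem{christ}
M.~Christ, {\em Weak type $(1,1)$ bounds for rough operators}, Ann. of Math. {\bf 128} (1988), 19--42.

\bibitem{fef}
C.~Fefferman, {\em Inequalities for strongly singular convolution operators}, Acta Math. {\bf 124} (1970), 9--36.

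\bibitem{fs}
C.~Fefferman and E.~M.~Stein, {\em Some maximal inequalities}, Amer. J. Math. {\bf 93} (1971), 107--115.

\bibitem{gat10}
G.~G\'at, {\em Almost everywhere convergence of Fej\'er and logarithmic means of subsequences of partial sums of the Walsh-Fourier series of integrable functions}, J. Approx. Theory {\bf 162} (2010), 687--708.

\bibitem{gat19}
G.~G\'at, {\em Ces\`aro means of subsequences of partial sums of trigonometric Fourier series}, Constr. Approx. {\bf 49} (2019), 59--101.

\bibitem{gat24}
G.~G\'at, {\em Almost everywhere divergence of Ces\`aro means of subsequences of partial sums of trigonometric Fourier series}, Math. Ann. {\bf 389} (2024), 4199--4231.

\bibitem{gat26}
G.~G\'at, {\em Riesz logarithmic means of subsequences of partial sums of trigonometric Fourier series}, Math. Z. {\bf 313} (2026), Paper No.~83.

\bibitem{gogwalsh}
U.~Goginava, {\em Almost everywhere convergence of arithmetic means of Walsh-Fourier partial sums along subsequences}, arXiv:2605.05146 (2026).

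\bibitem{gogpol}
U.~Goginava, {\em Ces\`aro means along polynomial subsequences of Fourier partial sums at Lebesgue points}, arXiv:2608.14008 (2026).

\bibitem{gogbel}
U.~Goginava, {\em A counterexample to Belinsky's conjecture on Ces\`aro means at Lebesgue points}, arXiv:2608.30575 (2026).

\bibitem{gogtrans}
U.~Goginava, {\em A transfer principle for divergent subsequence Ces\`aro means in Orlicz spaces}, arXiv:2612.03676 (2026).

\bibitem{goss}
R.~P.~Gosselin, {\em On the divergence of Fourier series}, Proc. Amer. Math. Soc. {\bf 9} (1958), 278--282.

\bibitem{hunt}
R.~A.~Hunt, {\em On the convergence of Fourier series}, Orthogonal expansions and their continuous analogues, Southern Illinois University Press, Carbondale, 1968, pp.~235--255.

\bibitem{kolm}
A.~Kolmogoroff, {\em Une s\'erie de Fourier-Lebesgue divergente presque partout}, Fund. Math. {\bf 4} (1923), 324--328.

\bibitem{mv}
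H.~L.~Montgomery and R.~C.~Vaughan, {\em The large sieve}, Mathematika {\bf 20} (1973), 119--134.

\bibitem{sws}
F.~Schipp, W.~R.~Wade and P.~Simon, {\em Walsh series. An introduction to dyadic harmonic analysis}, Adam Hilger, Bristol, 1990.

\bibitem{stein}
E.~M.~Stein, {\em On limits of sequences of operators}, Ann. of Math. {\bf 74} (1961), 140--170.

\bibitem{tvv}
T.~Tao, A.~Vargas and L.~Vega, {\em A bilinear approach to the restriction and Kakeya conjectures}, J. Amer. Math. Soc. {\bf 11} (1998), 967--1000.

\bibitem{wilson}
B.~Wilson, {\em On almost everywhere convergence of strong arithmetic means of Fourier series}, arXiv preprint, April 2013.

\bibitem{zt}
N.~A.~Zagorodni\u{\i} and R.~M.~Trigub, {\em A question of Salem}, Theory of Functions and Mappings, Naukova Dumka, Kiev, 1979, pp.~97--101 (Russian).

\bibitem{zal}
Z.~Zalcwasser, {\em Sur la sommabilit\'e des s\'eries de Fourier}, Studia Math. {\bf 6} (1936), 82--88.

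\end{thebibliography}

\end{document}
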